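# The Type IIB flow performs flops in finite time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact complex threefold with trivial canonical bundle that contains a $(-1,-1)$-curve. In every balanced class of $X$ we construct solutions of the Type IIB flow that contract the curve in finite time and then continue smoothly on the flop of $X$. In particular, the flow develops finite-time singularities on the general quintic, in the class of its Ricci-flat Kähler metric. This answers negatively the long-time existence and convergence problem of Phong, Picard and Zhang. The singularities are of Type II and are modelled on the Candelas–de la Ossa metric. They can occur with bounded dilaton and bounded torsion 1-form.

## 1. Introduction

Let $X$ be a compact complex threefold with a nowhere vanishing holomorphic 3-form $\Omega$. Put $\mu=6i\,\Omega\wedge\bar\Omega$ and $\|\Omega\|_\omega^2=\mu/\omega^3$. A Hermitian metric $\omega$ is *conformally balanced* if $\Theta=\|\Omega\|_\omega\,\omega^2$ is closed. Its *balanced class* is $[\Theta]\in H^{2,2}_{BC}(X,\mathbb R)$. Given a closed real $(2,2)$-form $\Psi$, the Type IIB flow is

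$$\partial_t\big(\|\Omega\|_\omega\,\omega^2\big)=i\partial\bar\partial\omega-\Psi. \tag{1.1}$$

For $\Psi=0$ this is the Anomaly flow with zero slope. It then preserves the balanced class, and its stationary points are the Ricci-flat Kähler metrics.

### Previous results

The basic question is whether the flow with $\Psi=0$ exists for all time on a Kähler manifold, and whether it converges when $[\Theta]$ is the square of a Kähler class. The problem was raised by Phong, Picard and Zhang [PPZ]; see also the introduction of [BV]. Picard [P, §5] asked whether an auxiliary pluriclosed metric could be used to prevent finite-time singularities. The following was known.

- The flow exists for all time and converges if $\Theta(0)$ is the square of a Kähler form [PPZ]. The same holds if $\Theta(0)$ is smoothly close to the square of a Ricci-flat Kähler form (Bedulli–Vezzoni [BV]).
- The flow continues as long as the metrics stay uniformly equivalent and the torsion 1-form $\tau=\partial\log\|\Omega\|_\omega$ stays bounded (Fei–Phong–Picard–Zhang [FPPZ]). Gallo and Vezzoni [GV] give a general Calabi estimate of this kind.
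- Finite-time singularities occur on some non-Kähler manifolds, such as quotients of $SL(2,\mathbb C)$; see [P, §5].
- For the pluriclosed flow, Streets [St] recently proved long-time existence and convergence for all pluriclosed initial data on compact Kähler Calabi–Yau manifolds.

To my knowledge, no finite-time singularity of the source-free Type IIB flow on a compact Kähler manifold was known, and no solution had been continued through a change of manifold.

### Results

A *$(-1,-1)$-curve* is a smooth rational curve $\Gamma\subset X$ with normal bundle $\mathcal O(-1)^{\oplus2}$. Let $X^+\supset\Gamma^+$ be its flop, so that $X^+\setminus\Gamma^+=X\setminus\Gamma$. Fix an integer $j\ge2$ and set

$$a(t)=(-t)^j,\qquad X_t=\begin{cases}X,&a(t)>0,\\ X\setminus\Gamma,&a(t)=0,\\ X^+,&a(t)<0.\end{cases}$$

The union $\mathcal M=\bigcup_{|t|\le T}X_t\times\{t\}$ is a smooth spacetime. Near the curve we have the Candelas–de la Ossa metrics $\chi_a$, recalled in §2. They give the curve area $4\pi|a|$, and $\chi_0$ is a cone. Their curvature scale $r$ is comparable to $|a|^{1/2}$ plus the distance to the curve.

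**Theorem 1.** *Let $\Gamma\subset X$ be a $(-1,-1)$-curve. Let $\omega_*$ be any conformally balanced metric on $X$, with associated form $\Theta_*$. Assume that $\Psi$ vanishes near $\Gamma$, for instance $\Psi=0$. For every $j\ge2$ there are $T>0$ and a smooth conformally balanced solution $\omega(t)$ of (1.1) on $\mathcal M$ with the following properties.*

1. *For $t<0$ we have $[\Theta(t)]=[\Theta_*]-t[\Psi]$ in $H^{2,2}_{BC}(X,\mathbb R)$. The forms $\Theta(t)$, $t<0$, can be taken arbitrarily close to $\Theta_*$ in $L^1$.*
2. *On a fixed neighbourhood of the curve, with norms and derivatives taken with respect to $\chi_{a(t)}$,*
$$\sum_{i\le5}r^i\,\big|\nabla^i(\omega(t)-\chi_{a(t)})\big|\le C\,(r^2+|t|)^{(2j-3)/4}.$$
3. *As $t\to0$ from either side, the curve has area $(4\pi+o(1))|t|^j$, and $\sup|\mathrm{Rm}|$ is comparable to $|t|^{-j}$. The metrics $|t|^{-j}\omega(t)$, based on the curve, converge to the Candelas–de la Ossa metric. The spaces $(X_t,\omega(t))$ converge in the Gromov–Hausdorff sense to the completion of $(X\setminus\Gamma,\omega(0))$, which has one conical point.*
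4. *The function $\log\|\Omega\|_\omega$ is bounded on $\mathcal M$. If $j\ge4$, so is $|\tau|_\omega$.*

For odd $j$ the flow passes from $X$ to its flop. For even $j$ the curve reappears in $X$.

**Corollary 2.** *Let $\Psi=0$.*

(a) *Suppose $X$ is Kähler and contains a $(-1,-1)$-curve, as the general quintic does. For every Kähler class $\alpha$, the balanced class $\alpha^2$ contains smooth initial data whose flow becomes singular in finite time. Such data are $L^1$-dense among the positive forms in the class.*

(b) *The bound on the metric in the extension theorems of [FPPZ] cannot be omitted, even on projective manifolds and with a two-sided bound on $\|\Omega\|_\omega$.*

(c) *The flow can turn a projective threefold into a non-Kähler one, and a non-Kähler threefold into a projective one.*

*Proof.* Lines on a general quintic are $(-1,-1)$-curves [K]. Parts (a) and (b) follow from Theorem 1 and uniqueness of smooth solutions [PPZ].

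For (c), flop such a line with $j=3$. We have $b_2(X^+)=1$. The proper transform of a hyperplane section has degree $-1$ on $\Gamma^+$ and positive degree on curves disjoint from $\Gamma^+$, so $X^+$ is not Kähler. For the reverse direction, apply Theorem 1 to $(X^+,\Gamma^+,\omega(T))$. ∎

We do not claim that these singularities are generic, or that the continuation is unique.

### Method

A $(2,2)$-class does not determine the area of a curve. We show that on the cone, one mode of the linearized flow obeys the radial heat equation in two real dimensions, and that this mode drives the area of the curve. Caloric polynomials therefore give approximate solutions (§3).

To correct them we need a right inverse of the linearized operator whose solutions vanish to high order at the singular point of spacetime (§4). The area mode is exactly critical for Hardy's inequality. An explicit Hardy inequality with an arbitrarily small loss (Lemma 3) handles this.

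Producing Type II singularities from higher modes on a cone is an idea of Velázquez [V], used for Ricci flow by Stolarski [S]. Brendle and Kapouleas [BK] glued Ricci-flat bubbles of varying size along a flow. Metric continuity of flops through families of Ricci-flat Kähler metrics was proved in [RZ, So].

## 2. The local model

We write $D=d+d^*$ and $\Delta=D^2\ge0$. On a Kähler manifold, $\Delta=2\Delta_{\bar\partial}$ and $[\Lambda,\partial]=i\bar\partial^*$. Throughout, $\zeta$ is a smooth nonincreasing function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

### 2.1 The flow is quadratic

Every positive $(2,2)$-form is $\sigma^2$ for a unique Hermitian metric $\sigma$. Moreover, $\|\Omega\|_\omega\omega^2=\sigma^2$ exactly when $\omega=(\sigma^3/\mu)\sigma$.

In coordinates, $\sigma^2$ is a constant multiple of the cofactor matrix of $\sigma$, and $\operatorname{cof}\operatorname{cof}\sigma=(\det\sigma)\sigma$. Hence there is a pointwise symmetric bilinear map $\times$ from real $(2,2)$-forms to real $(1,1)$-forms, depending only on $\mu$, such that $\sigma^2\times\sigma^2=(\sigma^3/\mu)\sigma$. The flow becomes

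$$\partial_t\Theta=i\partial\bar\partial(\Theta\times\Theta)-\Psi,\qquad \omega=\Theta\times\Theta. \tag{2.1}$$

Differentiating the definition of $\times$ and using $\Lambda_\sigma(\sigma\wedge\alpha)=\alpha+(\Lambda_\sigma\alpha)\sigma$ gives

$$2\,\sigma^2\times h=\tfrac12(\sigma^3/\mu)\,\Lambda_\sigma h. \tag{2.2}$$

### 2.2 The conifold

Let $Z=\{z_1\otimes z_2: z_1,z_2\in\mathbb C^2\setminus0\}$. Its two small resolutions $Y$ and $Y^+$ are the closures of the graphs of $[z_1]$ and $[z_2]$. Each is the total space of $\mathcal O(-1)^{\oplus2}$. Put

$$x=|z_1|^2|z_2|^2=e^s,\quad y=x^{2/3},\quad \omega_i=i\partial\bar\partial\log|z_i|^2,\quad \nu=i\partial s\wedge\bar\partial s,\quad \xi=\omega_1-\omega_2.$$

A prime denotes $d/ds$. For functions of $s$,

$$i\partial\bar\partial(b_1\omega_1+b_2\omega_2)=(b_1'+b_2')\,\omega_1\omega_2+\nu\,(b_1''\omega_1+b_2''\omega_2). \tag{2.3}$$

On the model we take $\mu=4x^2\omega_1\omega_2\nu$. In the coordinates $z_1=(1,w)$, $z_2=z$ on $Y$, this is a constant multiple of the Euclidean volume form. It equals $6i\,\Omega_0\wedge\bar\Omega_0$ for a multiple $\Omega_0$ of the standard holomorphic volume form.

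For $a\in\mathbb R$, define $m\ge|a|$ by $(m-|a|)^2(m+2|a|)=x^2$, and set

$$\chi_a=(m+a)\,\omega_1+(m-a)\,\omega_2+m'\nu .$$

These are the metrics of [CO]. They are closed, and $\chi_a^3=\mu$ because

$$m'=\frac{2x^2}{3(m^2-a^2)}=\frac{2(m-|a|)(m+2|a|)}{3(m+|a|)}.$$

For $a>0$, the function $m-a$ is smooth in $x$ with a simple zero at $x=0$. Thus $\chi_a$ is a Kähler metric on $Y$. For $a<0$ it is one on $Y^+$. The metric $\chi_0$ is a cone with radius $\sqrt{3y}$. Directly,

$$\max(y,|a|)\le m\le y+|a|,\qquad |\partial_am|\le1,\qquad \tfrac43(m-|a|)\le|dm|^2=2m'\le\tfrac43m. \tag{2.4}$$

By (2.3) we have $\chi_a^2=i\partial\bar\partial\beta_a$, where

$$\beta_a=\sum_{i=1}^2\Big(\int_{-\infty}^sf_i\Big)\omega_i,\qquad f_{1,2}=m^2-a^2\pm2a(m-|a|).$$

For $a>0$ the form $\beta_a$ is smooth on $Y$. Indeed $f_1=(m-a)(m+3a)$ and $f_2=(m-a)^2$, while $\omega_1$ and $x^2\omega_2$ are smooth. For $a<0$ it is likewise smooth on $Y^+$.

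Let $\phi_\theta$ be fibre multiplication by $\theta>0$. Then $\phi_\theta^*\chi_a=\theta^{4/3}\chi_{\theta^{-4/3}a}$. For large $y/|a|$, the ratio $m/y$ is an analytic function of $|a|/y$ of the form $1+O(a^2/y^2)$. So the $\chi_a$ have uniformly bounded geometry at scale $\sqrt m$.

Write $|u|_l=\sum_{i\le l}m^{i/2}|\nabla^iu|$. For every $l$ and $a\neq0$,

$$\begin{aligned}
&|\partial_a\chi_a|_l\le C/m &&\text{everywhere},\\
&|\partial_a\beta_a|_l\le C&&\text{on }\{y\le2|a|\},\\
&|\xi|_l\le \frac Cy,\quad |\chi_a-\chi_0|_l\le \frac{C|a|}y,\quad |\partial_a\beta_a-3y\xi|_l\le \frac{C|a|}y\log\frac{2y}{|a|}&&\text{on }\{y\ge|a|\}.
\end{aligned} \tag{2.5}$$

By scaling, it suffices to check these for $|a|=1$, where they follow from the expansion of $m$. For the last estimate, integrate $\partial_af_{1,2}=\pm2y+O(|a|)$ in $s$.

### 2.3 A Hardy inequality

The next proof is a Kähler version of the stress-energy argument behind Price's monotonicity formula [Pr].

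**Lemma 3.** *There is an absolute constant $C$ with the following property. Let $0<\delta\le1$ and $a\in\mathbb R$. Let $\alpha$ be a compactly supported real $(1,1)$- or $(2,2)$-form on $Y$, $Z$ or $Y^+$, according as $a>0$, $a=0$ or $a<0$. Then, with respect to $\chi_a$,*

$$\delta^2\int m^{\delta-1}|\alpha|^2\le C\int m^\delta|D\alpha|^2 .$$

*Proof.* By symmetry and the Hodge star, we may assume that $a\ge0$ and that $\alpha$ has type $(1,1)$. Put

$$S=2(\Lambda\alpha)\,\alpha\wedge\chi_a-\tfrac12(\Lambda\alpha)^2\chi_a^2-\alpha^2 .$$

The Kähler identities give $|d\Lambda\alpha|\le C|D\alpha|$, so $|dS|\le C|\alpha||D\alpha|$. Let $\eta$ be a real $(1,1)$-form with largest eigenvalue $\eta_{\max}$. In a unitary frame diagonalizing $\alpha$,

$$S\wedge\eta=\sum_i(|\alpha|^2-2\alpha_i^2)\,\eta_{i\bar i}\,d\mathrm{vol}\ \ge\ (\operatorname{tr}\eta-2\eta_{\max})\,|\alpha|^2\,d\mathrm{vol}.$$

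Take $\eta=i\partial\bar\partial W$, where $W$ is the smooth radial function with $W'=g:=(m-a)(m+a)^{\delta-1}$. The eigenvalues of $\eta$ are

$$\frac g{m+a},\qquad \frac g{m-a},\qquad \frac{dg}{dm}=\frac g{m-a}-(1-\delta)\frac g{m+a}.$$

The second is the largest. Hence $\operatorname{tr}\eta-2\eta_{\max}=\delta V$, where $V=(m-a)(m+a)^{\delta-2}$. By (2.4), $|dW|^2=2g^2/m'\le CVm^\delta$. Stokes' theorem now gives

$$\delta\int V|\alpha|^2\le C\int V^{1/2}m^{\delta/2}|\alpha||D\alpha|,$$

and therefore $\delta^2\int V|\alpha|^2\le C\int m^\delta|D\alpha|^2$.

On $\{m\ge2a\}$ we have $V\ge cm^{\delta-1}$. For the remaining region, scale so that $a=1$. The Hölder, Sobolev and Gårding inequalities give

$$\int_{m\le1+\epsilon}|\alpha|^2\le o(1)\int_{m\le3}\big(|D\alpha|^2+|\alpha|^2\big)\qquad(\epsilon\to0).$$

Fixing a small $\epsilon$ and absorbing, we get $\int_{m\le3}|\alpha|^2\le C\int_{m\le3}(|D\alpha|^2+V|\alpha|^2)$. This completes the proof. ∎

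## 3. The approximate solution

### 3.1 A conical metric in the given class

The next lemma is a version of a construction of Fu, Li and Yau [FLY]. We include a proof because we start from an arbitrary balanced metric.

**Lemma 4.** *A neighbourhood of $\Gamma$ can be identified with $U=\{x<x_0\}\subset Y$ so that $\Omega=\Omega_0$. There is a real $(1,1)$-form $\vartheta$ on $X\setminus\Gamma$ such that $\vartheta-\beta_0$ extends smoothly across $\Gamma$, and*

$$\Theta_0=\Theta_*+i\partial\bar\partial\vartheta$$

*is positive and equals $\chi_0^2$ near $\Gamma$. The form $\Theta_0$ can be taken arbitrarily close to $\Theta_*$ in $L^1$.*

*Proof.* A $(-1,-1)$-curve has a neighbourhood biholomorphic to a neighbourhood of the zero section of $Y$; see [F]. Write $\Omega=f\Omega_0$ there, and put $G=\int_0^12\theta\,\phi_\theta^*f\,d\theta$. The map $p\mapsto\sqrt{G(p)}\,p$ is a biholomorphism near $\Gamma$. It pulls $\Omega_0$ back to $(G+\frac12z\cdot\partial_zG)\Omega_0=f\Omega_0$. This proves the first assertion.

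The set $U$ retracts onto $\Gamma$ and is a union of two Stein open sets. Hence $H^4(U,\mathbb R)=0$, and $H^{p,q}_{\bar\partial}(U)=0$ for $q\ge2$. Write $\Theta_*=d\alpha$ on $U$ with $\alpha$ real. After subtracting an exact form, we may assume $\alpha^{0,3}=0$. Then $\alpha^{1,2}$ is $\bar\partial$-closed, hence $\bar\partial$-exact. It follows that $\Theta_*=i\partial\bar\partial\gamma$ on $U$ for a smooth real $\gamma$.

Expand $\phi_\theta^*\gamma=\gamma_0+\theta\gamma_1+O(\theta^2)$. Every monomial of a $(2,2)$-form contains at least two fibre differentials, so $\phi_\theta^*\Theta_*=O(\theta^2)$. Thus $\gamma_0$ and $\gamma_1$ are $\partial\bar\partial$-closed, and we subtract them from $\gamma$. Now $\gamma$ and all its derivatives are $O(x)$ in the dilation-invariant metric $\kappa=\omega_1+\omega_2+\nu$.

For small $\eta>0$ and much smaller $\epsilon>0$, put

$$b=\int_{-\infty}^s\Big(\zeta(2x/\epsilon)\,y^2+\big(1-\zeta(2x/\epsilon)\big)\,\eta x^{1/2}\Big),\qquad
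\vartheta=\zeta(4x/x_0)\,b\,(\omega_1+\omega_2)-\zeta(x/\epsilon)\,\gamma .$$

Since $y^2<\eta x^{1/2}$ for $x\le\epsilon$, we have $b',b''>0$ and $b\le2\eta x^{1/2}$. By (2.3), the form $i\partial\bar\partial(b(\omega_1+\omega_2))$ is positive. It equals $\chi_0^2$ for $x\le\epsilon/2$, and it is at least $\frac\eta4x^{1/2}\kappa^2$ for $x\ge\epsilon$.

The form $\Theta_*-i\partial\bar\partial(\zeta(x/\epsilon)\gamma)$ vanishes for $x\le\epsilon$ and equals $\Theta_*$ for $x\ge2\epsilon$. In between, its $\kappa$-norm is $O(x)$. The cutoff at $x\approx x_0$ contributes $O(\eta)$. So $\Theta_0>0$ if first $\eta$, and then $\epsilon$, is small enough.

Finally, smooth metrics on $X$ are bounded by $C\kappa$ near $\Gamma$. The same formulas then give $\|\Theta_0-\Theta_*\|_{L^1}=O(\eta+\epsilon)$. ∎

### 3.2 Reference metrics

Fix $m_0\le1$ such that $\Theta_0=\chi_0^2$ and $\Psi=0$ on $\{y\le9m_0\}$. Let $\zeta_1=\zeta(y/4m_0)$. From now on $a=a(t)$. Define

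$$\Sigma_t=\Theta_0+i\partial\bar\partial\big(\zeta_1(\beta_a-\beta_0)\big)+\int_0^t\big(i\partial\bar\partial(\zeta_1\chi_{a(t')})-\Psi\big)\,dt' .$$

This form equals $\chi_a^2$ on $\{y\le4m_0\}$, so it is smooth on $X_t$. Elsewhere it is smooth in space, $C^1$ in time, and equal to $\Theta_0$ at $t=0$. So for small $|t|$ we have $\Sigma_t=\sigma_t^2$ for a Hermitian metric $\sigma_t$ on $X_t$. For $t<0$, Lemma 4 gives

$$[\Sigma_t]=[\Theta_*]-t[\Psi]. \tag{3.1}$$

Unless stated otherwise, norms and integrals now refer to $\sigma_t$. Set

$$r=\min(m,m_0)^{1/2},\qquad \rho=(r^2+|t|)^{1/2},\qquad |u|_l=\sum_{i\le l}r^i|\nabla^iu|,$$

with $r=m_0^{1/2}$ outside $U$. For $R>0$ the set $\{\rho\ge R\}\subset\mathcal M$ is compact. From (2.4), (2.5) and $r^2\ge|t|^j$ we get

$$|dr|\le C,\qquad |\partial_tr^2|\le|\dot a|,\qquad |\partial_t\sigma|_l\le C(1+|\dot a|r^{-2})\le C\rho^{-2},\qquad \rho^j\le Cr. \tag{3.2}$$

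### 3.3 The mode that moves the curve

Let $P$ be a function of $y$. By (2.3), $i\partial\bar\partial(P\xi)=P''\nu\wedge\xi$. Also $\Lambda_{\chi_0}(\nu\wedge\xi)=\xi/y'$. Therefore

$$\tfrac12\Lambda_{\chi_0}\,i\partial\bar\partial(P\xi)=\tfrac13\,\partial_y(y\,\partial_yP)\,\xi .$$

We choose

$$P=\sum_{n=2}^{j+1}\frac{3^n}{(n!)^2}\,a^{(n-1)}(t)\,y^n .$$

Comparing coefficients gives the key identity

$$\tfrac12\Lambda_{\chi_0}\,i\partial\bar\partial(P\xi)=\partial_t(3ay+P)\,\xi . \tag{3.3}$$

For a small $\varepsilon<m_0$, to be fixed in §5, and for $T^j<\varepsilon/2$, put

$$K=\zeta(y/\varepsilon)\big(1-\zeta(y/|a|)\big)P\xi,\qquad k=i\partial\bar\partial K,\qquad \bar\Theta=\Sigma+k.$$

The factor $1-\zeta(y/|a|)$ is understood to be $1$ at $t=0$. We have $|P|\le Cy^2\rho^{2j-2}$, with the same bound for its $y\partial_y$-derivatives. Hence, with $C$ independent of $\varepsilon$ and $T$,

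$$|k|_{10}\le C\rho^{2j-2},\qquad \rho^2\le2(\varepsilon+T)\ \text{ on }\operatorname{supp}k. \tag{3.4}$$

By construction,

$$\partial_t\bar\Theta=i\partial\bar\partial(\bar\Theta\times\bar\Theta-F_0)-\Psi,\qquad
F_0:=\bar\Theta\times\bar\Theta-\zeta_1(\chi_a+\partial_t\beta_a)-\partial_tK. \tag{3.5}$$

**Lemma 5.** *For fixed $\varepsilon$ and any $N<4j-1$, we have $\big\|\rho^{-N}r^{-1}|F_0|_{10}\big\|_{L^2(\mathcal M)}\to0$ as $T\to0$.*

*Proof.* Outside $\{y\le\varepsilon\}$ the integrand is bounded. On $\{y\le\varepsilon\}$, (2.2) gives

$$F_0=\tfrac12\Lambda_{\chi_a}k+k\times k-\dot a\,\partial_a\beta_a-\partial_tK .$$

We claim that on this set

$$|F_0|_{10}\le C\rho^{4j-2}\,r^{-2}\log(4/\rho). \tag{3.6}$$

Where $y\le2|a|$, we have $r^2\simeq|t|^j$ and $\rho^2\simeq|t|$. Each of the four terms is $O(|t|^{j-1})$ there, which gives (3.6).

Where $y\ge2|a|$, the identity (3.3) gives

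$$F_0=\tfrac12(\Lambda_{\chi_a}-\Lambda_{\chi_0})k+k\times k-\dot a\,(\partial_a\beta_a-3y\xi).$$

By (2.5) and (3.4), these three terms are bounded by constant multiples of

$$|t|^j\rho^{2j-2}r^{-2},\qquad \rho^{4j-4},\qquad |t|^{2j-1}r^{-2}\log(1/|t|).$$

This proves (3.6).

The set $\{r\le R\}\subset X_t$ has volume $O(R^6)$, and $r^2\ge|t|^j$. So $\int_{X_t}r^{-6}\le C\log(1/|t|)$. The region $\{\rho\simeq R\}$ therefore contributes $O\big(R^{2(4j-1-N)}\log^3(4/R)\big)$ to the squared norm. This is summable over dyadic $R$. Since $F_0$ does not depend on $T$, dominated convergence finishes the proof. ∎

## 4. The linear problem

### 4.1 The oscillator on the cone

On real $(1,1)$-forms on $(Z,\chi_0)$, with $L^2$ product $(\cdot,\cdot)$, consider

$$\mathcal H=\tfrac14\Delta+\tfrac34y,\qquad q(w)=\int_Z\Big(\tfrac14|Dw|^2+\tfrac34y|w|^2\Big).$$

Let $\mathcal V$ be the closure of $C_c^\infty(Z)$ in the norm $(q(w)+\|w\|^2)^{1/2}$. The embedding $\mathcal V\subset L^2$ is compact. Indeed, Lemma 3 controls the mass near the vertex, the potential controls it near infinity, and Rellich's theorem applies in between. So $q$ has discrete spectrum.

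Fix exponents

$$M=4j-\tfrac32,\qquad N\in\big(4j-\tfrac54,\ 4j-1\big),$$

such that $\lambda=(N+2)/2$ is not an eigenvalue. Put $q_\lambda=q-\lambda\|\cdot\|^2$.

Approximate in $\mathcal V$ the eigenforms with eigenvalue below $\lambda$. This gives a finite-dimensional space $E\subset C_c^\infty(Z)$ such that

$$q_\lambda\text{ is negative definite on }E\text{ and positive definite on }\mathcal V\cap E^\perp. \tag{4.1}$$

Here $E^\perp$ is the $L^2$-orthogonal complement. Let $(e_i)$ be an $L^2$-orthonormal basis of $E$.

We will need a criterion for membership in $\mathcal V$. For $w\in L^2\cap H^1_{\rm loc}(Z)$,

$$q(w)<\infty\quad\text{and}\quad \sup_{0<\delta\le1}\delta^2\int_{y\le1}y^{\delta-1}|w|^2<\infty\quad\Longrightarrow\quad w\in\mathcal V. \tag{4.2}$$

To see this, let $w_\delta=\min(y,1)^{\delta/2}w$. Then $q(w_\delta)$ is bounded uniformly in $\delta$. Also $y^{-1/2}w_\delta\in L^2$, so ordinary cutoffs and mollification show that $w_\delta\in\mathcal V$. Since $w_\delta\to w$ in $L^2$ as $\delta\to0$, weak compactness gives $w\in\mathcal V$.

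### 4.2 The right inverse

For real $(1,1)$-forms $F$ and real $(2,2)$-forms $h$ on the slices of $\mathcal M$, define a Hilbert space $\mathcal Y$ and a Banach space $\mathcal X$ by

$$\|F\|_{\mathcal Y}=\big\|\rho^{-N}r^{-1}|F|_{10}\big\|_{L^2(\mathcal M)},$$

$$\|h\|_{\mathcal X}=\big\|\rho^{-M}r^{-1}|h|_{10}\big\|_{L^2(\mathcal M)}+\operatorname*{ess\,sup}_t\big\|\rho^{-M}|h|_9\big\|_{L^2(X_t)} .$$

**Proposition 6.** *For small $T$ there is a linear map $\mathcal G:\mathcal Y\to\mathcal X$, bounded independently of $T$, such that $h=\mathcal GF$ is $i\partial\bar\partial$-exact on each slice and*

$$\partial_th=i\partial\bar\partial\,(2\Sigma\times h+F)\quad\text{on }\mathcal M. \tag{4.3}$$

The parameter $\varepsilon$ plays no role here. The rest of this section proves the proposition. We write $\|\cdot\|$ for the norm of $L^2(X_t)$, and $o(1)$ for quantities that tend to $0$ with $t$.

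Let $v=\sigma^3/\mu$. For a real $(1,1)$-form $B$, define

$$\mathcal AB=\tfrac12\operatorname{Re}\Big(v\,\Lambda\, i\partial\bar\partial B-i\partial(v\,\Lambda\bar\partial B)-\bar\partial(v\,\bar\partial^*B)\Big).$$

By the Kähler identities, $\mathcal A=-\frac14\Delta$ on $\{m\le4m_0\}$. Everywhere, $\mathcal A$ has the principal symbol of $-\frac v4\Delta$. By (2.2),

$$i\partial\bar\partial\mathcal AB=i\partial\bar\partial(2\Sigma\times i\partial\bar\partial B).$$

So it suffices to solve the strictly parabolic system

$$\partial_tB=\mathcal AB+F \tag{4.4}$$

with suitable estimates, and to put $h=i\partial\bar\partial B$. We are free to choose the initial value.

### Step 0. An energy inequality

Apply Lemma 3 to $\zeta(m/m_0)\rho^{-\delta}u$. For $t\ne0$, $0<\delta\le1$ and real $(1,1)$- or $(2,2)$-forms $u$ on $X_t$, this gives

$$\delta^2\int r^{2\delta-2}\rho^{-2\delta}|u|^2\le C\int\big(|Du|^2+\rho^{-2}|u|^2\big). \tag{4.5}$$

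Take $\delta=\frac14$ and note that $|\dot a|(\rho/r)^{1/2}\le C|t|^{3(j-1)/4}$. We obtain

$$|\dot a|\int r^{-2}|u|^2\le o(1)\int\big(|Du|^2+\rho^{-2}|u|^2\big). \tag{4.6}$$

Let $B$ solve (4.4), let $\psi$ be a locally Lipschitz function of $(r,t)$, and put $u=e^{-\psi}B$. Then, for $t\neq0$,

$$\frac12\frac d{dt}\|u\|^2+(1-o(1))\,\mathcal D(u)+\int\Big(\partial_t\psi-\tfrac14|d\psi|^2-C-o(1)\rho^{-2}\Big)|u|^2\le\int\langle e^{-\psi}F,u\rangle, \tag{4.7}$$

where, for a fixed $c_0>0$,

$$\mathcal D(u)=\tfrac14\int_{\{m\le m_0\}}|Du|^2+c_0\int_{X_t\setminus\{m\le m_0\}}|Du|^2 .$$

To prove (4.7), integrate by parts and use

$$\langle D(e^\psi u),D(e^{-\psi}u)\rangle=|Du|^2-|d\psi|^2|u|^2.$$

The remaining first-order terms of $\mathcal A$ are supported outside $\{m<4m_0\}$, where $d\psi=0$ and the geometry is bounded. They are absorbed by Gårding's inequality. The terms involving $\partial_t\sigma$ are handled by (3.2) and (4.6).

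### Step 1. Choice of the initial value

For $t<0$ take $\psi=3r^2/(2|t|)$. By (2.4) and (3.2),

$$|t|\big(\partial_t\psi-\tfrac14|d\psi|^2\big)\ge\frac{3r^2}{4|t|}-o(1).$$

Put $q_t(u)=|t|\,\mathcal D(u)+\frac3{4|t|}\int r^2|u|^2$. Then (4.7) gives

$$\frac{|t|}2\frac d{dt}\|u\|^2\le-(1-o(1))\,q_t(u)+o(1)\|u\|^2+|t|\,\|e^{-\psi}F\|\,\|u\|. \tag{4.8}$$

On the model region, rescale by setting $\hat u=|t|^{1/2}\phi^*_{|t|^{3/4}}u$. This is an $L^2$-isometry from $\chi_a$ to $\chi_{a/|t|}$. Since $j\ge2$, the metrics $\chi_{a/|t|}$ converge smoothly to $\chi_0$ on compact subsets of $Z$.

If $\chi_a$ were exactly the cone and $F=0$, then $u$ would satisfy

$$\partial_tu=-\tfrac14\Delta u-\frac{3y}{4t^2}u+\frac1{2|t|}\big(\nabla_{2y\partial_y}+3\big)u,$$

which says $|t|\partial_t\hat u=-\mathcal H\hat u$. On the supports of the $e_i$, the coefficients of the true equation for $\hat u$ differ from these by $o(1)$ in $C^2$. Put $c_i=(\hat u,e_i)$ and move all derivatives onto $e_i$. This gives

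$$|t|\,\dot c_i=-(\hat u,\mathcal He_i)+o(1)\|u\|+O\big(|t|\,\|e^{-\psi}F\|\big). \tag{4.9}$$

**Claim.** *There is $c>0$ such that, for all $t<0$ close to $0$ and all real $(1,1)$-forms $u\in H^1(X)$,*

$$(1-c)\,q_t(u)-\lambda\|u\|^2-2\sum_ic_i\,\big(\hat u,(\mathcal H-\lambda)e_i\big)\ge c\|u\|^2 . \tag{4.10}$$

*Proof.* Otherwise there are $t_n\uparrow0$ and $u_n$ with $\|u_n\|=1$ that violate (4.10) with $c=1/n$. Then $q_{t_n}(u_n)$ is bounded. A subsequence of the $\hat u_n$ converges to some $w$, weakly in $H^1_{\rm loc}(Z)$ and strongly in $L^2_{\rm loc}(Z)$. Moreover $q(w)\le\liminf q_{t_n}(u_n)$.

The potential term in $q_t$ prevents loss of mass at infinity. After rescaling, (4.5) gives

$$\delta^2\int_{m\le2}m^{\delta-1}|\hat u_n|^2\le C\qquad\text{for all }\delta\in(0,1].$$

This prevents loss of mass at the vertex, so $\|w\|=1$. By (4.2) it also shows that $w\in\mathcal V$.

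Let $p$ be the $L^2$-projection of $w$ to $E$. Passing to the limit,

$$0\ge q_\lambda(w)-2q_\lambda(w,p)=q_\lambda(w-p)-q_\lambda(p).$$

Since $w\ne0$, this contradicts (4.1). ∎

Put $J=\|u\|^2-2\sum c_i^2$, and recall that $2\lambda=N+2$. Combining (4.8), (4.9) and (4.10), we get for small $T$

$$\frac d{dt}\big(|t|^{-N-2}J\big)\le-c'|t|^{-N-3}\|u\|^2+C|t|^{-N-1}\|e^{-\psi}F\|^2 .$$

Fix $t_1\in(-T,0)$ and impose the two conditions

$$\hat u(-T)\in E,\qquad c_i(t_1)=0\ \text{ for all }i.$$

They give $J(-T)\le-\frac12\|u(-T)\|^2$ and $J(t_1)\ge0$. Also $|t|^{-N-1}e^{-2\psi}\le C\rho^{-2N-2}$. Integrating,

$$T^{-N-2}\|u(-T)\|^2+\int_{-T}^{t_1}|t|^{-N-3}\|u\|^2\,dt\le C\|F\|_{\mathcal Y}^2 . \tag{4.11}$$

For $F=0$, this shows that the linear map $E\ni\hat u(-T)\mapsto(c_i(t_1))\in\mathbb R^{\dim E}$ is injective. It is therefore bijective. So for every $F$ the two conditions determine a unique solution.

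The resulting linear maps $F\mapsto\hat u(-T)\in E$ are bounded uniformly in $t_1$. Since $\mathcal Y$ is separable, they converge pointwise along some sequence $t_1\uparrow0$. We obtain a solution $B$ on $X\times[-T,0)$, linear in $F$, that satisfies (4.11) with $t_1=0$.

Its initial value is supported where $r^2\simeq T$. Since $E$ is a fixed finite-dimensional space, (4.11) gives

$$\big\|\rho^{-N-2}|B(-T)|_{11}\big\|\le C\|F\|_{\mathcal Y}. \tag{4.12}$$

### Step 2. Polynomial weights and continuation past $t=0$

Now use (4.7) with

$$\psi=\tfrac{N+2}2\log\max(r^2+Lt,\,|t|),$$

where $L$ is a large constant and $LT\le1$. Then $e^{-\psi}\simeq\rho^{-N-2}$.

Let $\mathcal P=\{t<0,\ r^2\le2L|t|\}$. Outside $\mathcal P$ the maximum equals $\ell=r^2+Lt$, and $r^2/2\le\ell\le\min(2,L\rho^2)$. Hence, outside $\mathcal P$,

$$\partial_t\psi-\tfrac14|d\psi|^2-C\ \ge\ \frac{L-C'}{\ell}\ \ge\ \tfrac12\rho^{-2},$$

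where $C'$ is independent of $L$ and we fix $L\ge2C'$. On $\mathcal P$ the same expression is at least $-C/|t|$, and (4.11) bounds $\iint_{\mathcal P}|t|^{-N-3}|B|^2$. Integrating (4.7) over $t<0$ therefore gives

$$\sup_t\|\rho^{-N-2}B\|^2+\iint\Big(\rho^{-2N-6}|B|^2+\rho^{-2N-4}|DB|^2\Big)\le C\|F\|^2_{\mathcal Y}. \tag{4.13}$$

By (4.4) and (4.13), $B(t)$ has a limit $B(0)$ in $L^2_{\rm loc}(X\setminus\Gamma)$, and $\|\rho^{-N-2}B(0)\|\le C\|F\|_{\mathcal Y}$.

Take $t_n\downarrow0$. Solve (4.4) on $[t_n,T]$ with initial value $0$ on $\{y<t_n\}$ and $B(0)$ elsewhere. The metrics $\sigma_{t_n}$ and $\sigma_0$ are uniformly equivalent on the support of this datum. The set $\mathcal P$ contains no positive times, so (4.7) gives (4.13) on $[t_n,T]$, uniformly in $n$.

Pass to a weak limit of these linear solution operators. The limit solves (4.4) for $t>0$ and has initial value $B(0)$ on $X\setminus\Gamma$. Together with the solution for $t<0$, it gives a weak solution on all of $\mathcal M$. This solution is linear in $F$ and satisfies (4.13). By parabolic regularity it lies locally in $L^2_tH^{12}\cap C_tH^{11}$.

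### Step 3. Estimates for $h=i\partial\bar\partial B$

Outside $\{m<m_0/2\}$, the geometry and the weights are uniformly controlled. There the standard estimates bound $B$ in $L^2_tH^{12}\cap L^\infty_tH^{11}$ by $C\|F\|_{\mathcal Y}$.

On $\{m\le4m_0\}$ the metrics are Kähler, so

$$\big(\partial_t+\tfrac14\Delta\big)\bar\partial B=\bar\partial F,\qquad \big(\partial_t+\tfrac14\Delta\big)h=i\,d(\bar\partial F).$$

Suppose a form $w$ satisfies $(\partial_t+\frac14\Delta)w=f+dg$ there. Let $\varphi$ be a cutoff supported in $\{m\le2m_0,\ \rho\simeq R\}$ with $|d\varphi|^2+|\partial_t\varphi|\le CR^{-2}$. Test the equation with $\varphi^2w$ and use $|\partial_t\sigma|\le C\rho^{-2}$. This gives

$$\iint\varphi^2|Dw|^2\le C\iint_{\operatorname{supp}\varphi}\big(R^{-2}|w|^2+R^2|f|^2+|g|^2\big)+C\int_{t=-T}\varphi^2|w|^2 .$$

Apply this to $w=\bar\partial B$, multiply by $R^{-2N-2}$, and sum over dyadic $R$. We have $|\bar\partial B|\le|DB|$ and $|h|\le|D\bar\partial B|$. So (4.12) and (4.13) bound $\rho^{-N-1}h$ in $L^2(\mathcal M)$. Next apply it to $w=h$, with the factor $R^{-2N}$. Altogether,

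$$\|\rho^{-N-1}h\|_{L^2(\mathcal M)}+\|\rho^{-N}Dh\|_{L^2(\mathcal M)}\le C\|F\|_{\mathcal Y}.$$

Now apply (4.5) to $\rho^{-N}h$ with $\delta=1/(4j)$. Since $r\ge c\rho^j$ and $N-(j-1)\delta>M$, we get

$$\|\rho^{-M}r^{-1}h\|_{L^2(\mathcal M)}\le C\|F\|_{\mathcal Y}. \tag{4.14}$$

Finally, cover $\{m\le m_0\}\subset\mathcal M$ by parabolic cylinders $Q$ of radius $cr$ whose doubles $Q'$ have bounded overlap. By (3.2), $r$ and $\rho$ are comparable to constants on each $Q'$, and the rescaled metrics have uniformly bounded geometry. The standard local estimate is

$$\sup_t\int_{Q_t}|h|_9^2+\iint_Qr^{-2}|h|_{10}^2\le C\iint_{Q'}r^{-2}\big(|h|^2+|F|_{10}^2\big)+C\int_{Q'\cap\{t=-T\}}|h|_9^2 .$$

Multiply by $\rho^{-2M}$ and sum. By (4.12) and (4.14), $\|h\|_{\mathcal X}\le C\|F\|_{\mathcal Y}$. This proves Proposition 6. ∎

## 5. Proof of Theorem 1

### Existence

By (3.5) and Proposition 6, the form $\Theta=\Sigma+k+h$ solves (2.1) whenever

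$$h=\mathcal G\,(F_0+2k\times h+h\times h). \tag{5.1}$$

The Sobolev embedding $H^4\subset C^0$ on six-dimensional balls of radius $cr$ gives

$$|h|_5\le Cr^{-3}\rho^M\|h\|_{\mathcal X}\le C\rho^{\,j-3/2}\|h\|_{\mathcal X}. \tag{5.2}$$

We have $|h\times\tilde h|_{10}\le C(|h|_5|\tilde h|_{10}+|h|_{10}|\tilde h|_5)$. Also $N-M<\frac12\le j-\frac32$. Together with (3.4), this gives

$$\|h\times\tilde h\|_{\mathcal Y}\le C\|h\|_{\mathcal X}\|\tilde h\|_{\mathcal X},\qquad
\|k\times h\|_{\mathcal Y}\le C(\varepsilon+T)^{1/2}\|h\|_{\mathcal X},$$

with $C$ independent of $\varepsilon$ and $T$.

Fix $\varepsilon$ small, and then take $T$ small. By Lemma 5, the right side of (5.1) is a contraction of a small ball in $\mathcal X$. Its fixed point satisfies $\|h\|_{\mathcal X}\le C\|F_0\|_{\mathcal Y}$, which tends to $0$ with $T$.

By (3.4) and (5.2), $|k+h|$ is uniformly small. So $\Theta$ is closed and positive, and $\omega=\Theta\times\Theta$ is conformally balanced.

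Locally on $\mathcal M$ we have $\Theta\in L^\infty_tH^9$ and $\partial_t\Theta\in L^\infty_tH^7$, so $\omega$ is a classical solution of (1.1). For conformally balanced metrics, (1.1) is a strictly parabolic quasilinear system ([PPZ, Theorem 4]; see [FPPZ, §2] for the source term). Schauder theory shows that $\omega$ is smooth for $|t|<T$. We replace $T$ by $T/2$.

### Properties 1–3

The class of $\Theta(t)$ is given by (3.1), since $k$ and $h$ are $i\partial\bar\partial$-exact.

For the $L^1$ statement, note that $\Theta(t)\le C\chi_a^2$ near $\Gamma$. By (2.4), $\int_{m\le\eta}\chi_a^2\wedge\kappa=O(\eta^2)$ uniformly in $a$. So both $\Theta(t)$ and $\Theta_0$ have small mass near $\Gamma$. Away from $\Gamma$, the difference $\Theta(t)-\Theta_0$ is uniformly small when $\varepsilon$ and $T$ are small. With Lemma 4, this proves property 1.

On $\{m\le m_0\}$ we have $\Theta-\chi_a^2=k+h$. So (3.4) and (5.2) give

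$$|\Theta-\chi_a^2|_5+|\omega-\chi_a|_5\le C\rho^{\,j-3/2}. \tag{5.3}$$

This is property 2.

The curve has $\chi_a$-area $4\pi|a|$, and $|a|^{-1}\chi_a$ is isometric to the non-flat metric $\chi_1$. Hence (5.3) gives the area, the blow-up limit and the two-sided curvature bound in property 3.

The set $\{m\le\eta\}$ has $\omega(t)$-diameter $O(\sqrt\eta)$, and $\omega(t)\to\omega(0)$ smoothly on compact subsets of $X\setminus\Gamma$. This gives the Gromov–Hausdorff convergence. By (5.3), $\omega(0)$ is asymptotic to the cone $\chi_0$.

### Property 4

Write $\Theta=\varsigma^2$ and $w=\varsigma^3/\mu=\|\Omega\|_\omega^{-1/2}$. Since $\Theta$ is uniformly equivalent to $\Sigma$ and $\chi_a^3=\mu$, the function $\log w$ is bounded.

It remains to bound $|dw|$ when $j\ge4$. Where $r^2\ge|t|$, this follows from (5.3) and from smoothness away from the curve. So consider a point with $r^2\le|t_0|=:R^2$ at a time $t_0$ close to $0$. Let

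$$Q=\{y\le4R^2\}\times\{|t-t_0|\le R^2/2\}.$$

On $Q$ we have $\partial_t\varsigma^3=\frac32\varsigma\wedge i\partial\bar\partial(w\varsigma)$. Since $\varsigma\wedge d\varsigma=0$, this becomes

$$(\partial_tw)\,\mu=\tfrac32\,\Theta\wedge i\partial\bar\partial w-\tfrac32\,w\,i\partial\varsigma\wedge\bar\partial\varsigma .$$

This equation is in divergence form because $\Theta$ is closed. It is uniformly parabolic with respect to $\chi_{a(t_0)}$. That metric is Ricci-flat with Euclidean volume growth, so it satisfies a Euclidean Sobolev inequality. By scaling, the Sobolev constant does not depend on $t_0$.

By (5.3), the last term of the equation is $O(R^{2j-3}r^{-2})\,\mu$. For $p>3$ we have $\|r^{-2}\|_{L^p}\le CR^{-j(2-6/p)}$ on each slice of $Q$. Also $|w-1|\le C(|k|+|h|)$, so the root mean square of $w-1$ over $Q$ is

$$O(R^{2j-2}+R^{M-3})=O(R^{2j-2}).$$

Choose $p>3$ with $(j-1)(2-6/p)\le1$. Moser's local maximum estimate gives, on a smaller cylinder,

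$$|w-1|\le CR^{2j-2}+CR^{2j-3}\,R^{-(j-1)(2-6/p)}\le CR^{2j-4}.$$

The interior gradient estimate on a cylinder of radius $cr$ now yields

$$|dw|\le CR^{2j-4}/r\le CR^{\,j-4}.$$

This is bounded for $j\ge4$. Since $\tau=-2\,\partial\log w$, Theorem 1 is proved. ∎

## References

[BK] S. Brendle, N. Kapouleas, *Gluing Eguchi–Hanson metrics and a question of Page*, Comm. Pure Appl. Math. 70 (2017).

[BV] L. Bedulli, L. Vezzoni, *On the stability of the anomaly flow*, arXiv:2005.05670.

[CO] P. Candelas, X. de la Ossa, *Comments on conifolds*, Nuclear Phys. B 342 (1990).

[F] R. Friedman, *Simultaneous resolution of threefold double points*, Math. Ann. 274 (1986).

[FLY] J. Fu, J. Li, S.-T. Yau, *Balanced metrics on non-Kähler Calabi–Yau threefolds*, J. Differential Geom. 90 (2012).

[FPPZ] T. Fei, D. H. Phong, S. Picard, X. Zhang, *Estimates for a geometric flow for the Type IIB string*, arXiv, April 2020.

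[GV] M. Gallo, L. Vezzoni, *On the Calabi estimate of geometric flows of Hermitian metrics*, arXiv:2604.18195.

[K] S. Katz, *On the finiteness of rational curves on quintic threefolds*, Compositio Math. 60 (1986).

[P] S. Picard, *The Strominger system and flows by the Ricci tensor*, arXiv:2402.17770.

[PPZ] D. H. Phong, S. Picard, X. Zhang, *A flow of conformally balanced metrics with Kähler fixed points*, arXiv:1805.01029.

[Pr] P. Price, *A monotonicity formula for Yang–Mills fields*, Manuscripta Math. 43 (1983).

[RZ] X. Rong, Y. Zhang, *Continuity of extremal transitions and flops for Calabi–Yau manifolds*, arXiv:1012.2940.

[S] M. Stolarski, *Curvature blow-up in doubly-warped product metrics evolving by Ricci flow*, Mem. Amer. Math. Soc. (2024).

[So] J. Song, *On a conjecture of Candelas and de la Ossa*, arXiv:1201.4358.

[St] J. Streets, *Pluriclosed flow on Kähler manifolds*, arXiv:2611.11614.

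[V] J. J. L. Velázquez, *Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow*, Ann. Scuola Norm. Sup. Pisa 21 (1994).
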